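\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Hit}{\mathrm{Hit}(\Sigma,G)}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\w}{\overline{w}}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Strict convexity]{Strict convexity of length functions and shear coordinates on Hitchin components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split real simple Lie group and let $\mu$ be a complete geodesic lamination of a closed surface. We prove that, on the Hitchin component of $G$, the length of any geodesic current for any non-zero dominant weight is convex in the shear coordinates associated to $\mu$, and we compute the kernel of its Hessian. The Hessian is positive definite exactly when the current crosses every leaf of $\mu$. It follows that a filling current has a unique length-minimizing Hitchin representation, and that a Hitchin representation which is not self-dual \emph{strictly} dominates a self-dual one.
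\end{abstract}

\maketitle

\section{Introduction}

Extending a result of \cite{BBFS}, Th\'eret \cite{Theret} proved that the length of a measured lamination is convex on Teichm\"uller space in the shear coordinates of any complete geodesic lamination $\mu$, and strictly convex if the measured lamination crosses every leaf of $\mu$. Gendulphe \cite{Gendulphe} showed that the Hessian is then positive definite, and Mazzoli and Viaggi \cite{MV} gave a proof by anti-de Sitter geometry. In higher rank, Bridgeman and Labourie \cite{BL} obtained convexity along certain Hamiltonian flows. Recently Gupta \cite{Gupta} proved that the fundamental weight lengths of closed curves are convex in the Bonahon--Dreyer coordinates \cite{BD} of the Hitchin component of $\mathrm{PSL}_n(\R)$. He deduced a weak domination theorem and left open the question of strict domination.

We go beyond these results in two ways. We treat every split real simple group. More importantly, we determine for every geodesic current the exact directions in which the Hessian vanishes. As far as we know, strict convexity in these coordinates is new as soon as the rank is at least two, even for closed curves. It is the source of the applications.

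The plan is the following. Section \ref{sec:length} defines lengths and states the results we borrow. Sections \ref{sec:shear} and \ref{sec:coord} construct shear coordinates for a general split group. Convexity is proved in Section \ref{sec:convex}, first for a strip and then for the surface. Section \ref{sec:appl} contains the applications.\\

Let us state the results. Throughout, $\Sigma$ is a closed oriented surface with an auxiliary hyperbolic metric, and $\Gamma=\pi_1(\Sigma)$. The group $G$ consists of the real points of a split simple algebraic group of adjoint type, for instance $\PGL_n(\R)$. The \textbf{Hitchin component} $\Hit$ is the manifold of conjugacy classes of representations $\Gamma\to G$ that can be deformed to a Fuchsian representation in the principal $\PGL_2(\R)$ \cite{Hitchin}.

Let $\fa$ be a Cartan subspace and let $\lambda:G\to\fa$ be the Jordan projection. A linear form $\varphi$ on $\fa$ defines the length $\ell^\varphi_\gamma(\rho)=\varphi(\lambda(\rho(\gamma)))$ of $\gamma\in\Gamma$. The form is \textbf{dominant} if it is a non-negative combination of the fundamental weights. A \textbf{geodesic current} is a finite positive measure $\nu$ on $T^1\Sigma$ which is invariant under the geodesic flow. Closed geodesics and measured laminations are examples, and length extends continuously to a function $\ell^\varphi_\nu$ on $\Hit$. The \textbf{geodesics of $\nu$} are those tangent to its support, and their lifts to the universal covering $\widetilde\Sigma$. We say that $\nu$ \textbf{crosses} a leaf if one of its geodesics meets that leaf transversely.

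Fix a \textbf{complete} geodesic lamination $\mu$, that is, one whose complementary regions are ideal triangles. A \textbf{triangle} will mean a component of $\widetilde\Sigma\setminus\widetilde\mu$. A geodesic crosses a triangle if it meets two of its sides transversely. The \textbf{shear coordinates} of a Hitchin representation consist of a vector $\tau(R)$ for each triangle and a shear $\sigma(R,R')\in\fa$ for each pair of triangles. They identify $\Hit$ with an open convex cone $\cC$ in a vector space $E$ (Theorem \ref{thm:coord}). For $\PGL_2(\R)$ they are Thurston's coordinates, and for $\PGL_n(\R)$ they include those of Bonahon and Dreyer.

Given a current $\nu$, let $K(\nu)$ be the subspace of those $(\tau,\sigma)\in E$ such that $\tau(R)=0$ for every triangle crossed by a geodesic of $\nu$, and $\sigma(R,R')=0$ for any two triangles crossed by the same geodesic of $\nu$.

\begin{theorem}\label{thm:main}
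Let $\mu$ be a complete geodesic lamination, $\nu$ a geodesic current and $\varphi$ a non-zero dominant form.
\begin{enumerate}
\item The function $\ell^\varphi_\nu$ is convex in the shear coordinates on $\Hit$ associated to $\mu$.
\item At every point, the kernel of its Hessian is $K(\nu)$.
\item $K(\nu)=0$ if and only if $\nu$ crosses every leaf of $\mu$.
\end{enumerate}
Thus $\ell^\varphi_\nu$ is strictly convex if and only if $\nu$ crosses every leaf of $\mu$, and its Hessian is then everywhere positive definite.
\end{theorem}

The hypothesis on $\varphi$ is optimal: if $\varphi$ is not dominant, convexity fails for some $\mu$ and some simple closed curve (Proposition \ref{prop:sharp}).

Our first consequence extends the uniqueness of length minima on Teichm\"uller space, which goes back to Kerckhoff \cite{Kerckhoff}. A current is \textbf{filling} if its intersection number with every non-zero current is positive.

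\begin{corollary}\label{cor:min}
Let $\varphi\neq0$ be dominant and let $\nu\neq0$. Then $\ell^\varphi_\nu$ has at most one critical point on $\Hit$. Such a point is a non-degenerate global minimum, and it exists when $\nu$ is filling.
\end{corollary}

The automorphisms of the Dynkin diagram act on $G$, on $\fa$ and on $\Hit$.

\begin{corollary}\label{cor:dom}
Let $S$ be a group of diagram automorphisms and suppose that $\rho\in\Hit$ is not fixed by $S$. There are a point $j\in\Hit$ fixed by $S$ and a constant $c<1$ such that
$$N\big(\lambda(j(\gamma))\big)\le c\,N\big(\lambda(\rho(\gamma))\big)$$
for all $\gamma\in\Gamma$ and all norms $N$ on $\fa$ invariant under $S$ and the Weyl group.
\end{corollary}

For $\PGL_n(\R)$, the fixed points of the diagram involution are the self-dual representations, that is, the symplectic or orthogonal ones. Every other Hitchin representation therefore strictly dominates a self-dual one, in Hilbert length and in translation length simultaneously. For $n=3$ and Hilbert length this is due to Tholozan \cite{Tholozan}. Gupta \cite{Gupta} proved it for all $n$ with $c=1$, for each of these two lengths, confirming a conjecture of Lee--Zhang and Tholozan.\\

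Several ingredients come from earlier work. Deducing convexity from sums of exponentials is an idea of Kingman \cite{Kingman}, and it is the mechanism of \cite{Gupta}. The positivity theorem that makes it available for all $G$ is due to Ishibashi and Oya \cite{IO}. Our coordinates adapt those of \cite{BD}, where an extension to split groups is indicated but not carried out. Our infinite products are the slithering maps of that paper; see also \cite{MMMZ,BG}. The new points are Lemmas \ref{lem:super} and \ref{lem:rigid}. They give a lower bound for the Hessian which is proportional to the time spent in a flow box, and which therefore passes from closed curves to currents.

\section{Length of geodesic currents and positivity}\label{sec:length}

\subsection{Notation}

Fix a pinning of $G$, with opposite Borel subgroups $B^\pm$, unipotent radicals $U^\pm$, simple roots $\alpha_i$, coroots $\alpha_i^\vee$ and reflections $s_i$. Put $A=\exp\fa$. A \textbf{flag} is a conjugate of $B^+$. Let $\chi_i:U^\pm\to\R$ be the characters given by the simple root coordinates, and let $U^\pm_{>0}$ be Lusztig's positive semigroups \cite{Lusztig}. Let $\w$ be the standard lift of the longest element $w_0$ of the Weyl group; it satisfies $\w^2=1$. The anti-automorphism $g^\dagger=\w g^{-1}\w$ exchanges $U^+$ and $U^-$ and induces $\iota=-w_0$ on $\fa$. Expressions such as $\|g-1\|$ refer to the adjoint representation.

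The letter $\omega$ always denotes a non-zero dominant weight in the root lattice. Every dominant form is a non-negative combination of such weights. Let $V$ be the irreducible representation with highest weight $\omega$. A weight $\beta$ is \textbf{extremal} if it lies in the Weyl orbit of $\omega$. Its weight space is then a line $\R v_\beta$, and we write $v_\beta^*$ for the corresponding coordinate on $V$. For an endomorphism $g$ of $V$, put
$$\Delta_{\beta,\beta'}(g)=\langle v_\beta^*,gv_{\beta'}\rangle,\qquad \Delta=\Delta_{\omega,\omega}.$$
The $\chi_i$ are positive on $U^\pm_{>0}$. Moreover $\Delta_{\omega,\beta}$ does not vanish on $U^+_{>0}$, nor $\Delta_{\beta,\omega}$ on $U^-_{>0}$ \cite{Lusztig,FZ}.

For $g\in U^-B^+$, define $\delta(g)\in\fa$ by $\omega(\delta(g))=\log|\Delta(g)|$ for all $\omega$. Then $\delta(e^age^b)=a+\delta(g)+b$ and $\delta(g^\dagger)=\iota\delta(g)$.

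\subsection{Hitchin representations}

A cooriented geodesic $g$ of $\widetilde\Sigma$ has a left endpoint $g^+$ and a right endpoint $g^-$. Fix a base point $o\in\widetilde\Sigma$. A Hitchin representation $\rho$ is positive and Borel Anosov \cite{Labourie,FG,GW}. We use the following standard consequences; see \cite{BCLS} for (H3) and for the regularity statements.

\smallskip
\noindent\textbf{(H1)} There is an equivariant H\"older map $\xi$ from $\partial\widetilde\Sigma$ to the space of flags, which sends distinct points to transverse flags. It sends the fixed points of $\gamma\ne1$ to the attracting and repelling flags of $\rho(\gamma)$. If $\gamma_no\to z$ then, along a subsequence, $\rho(\gamma_n)F\to\xi(z)$ for all $F$ in a dense open set. The flag $\xi(z)$ depends analytically on $\rho$.

\smallskip
\noindent\textbf{(H2)} A \textbf{frame} over $g$ is an element $p\in G$ with $pB^\pm=\xi(g^\pm)$. It is \textbf{positive} if $p^{-1}\xi(z)\in U^+_{>0}B^-$ for a point $z$ lying ahead of $g$. This condition does not depend on $z$. The positive frames over $g$ form a single coset $pA$, and reversing the coorientation replaces it by $p\w A$.

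\smallskip
\noindent\textbf{(H3)} For each $\omega$ there is a H\"older function $f_\rho$ on $T^1\Sigma$, which can locally be chosen to depend analytically on $\rho$, with the following property. If $c$ is a geodesic with $c(0)$ and $c(t)$ at bounded distance from $o$ and $\gamma o$ respectively, then
$$\int_0^tf_\rho(c'(s))\,ds=\log\|\rho(\gamma)\|_V+O(1)=\log\|\rho(\gamma)v\|+O(1).$$
Here $v\in V$ is a unit vector in the highest weight line of the flag $\xi(\gamma^{-1}c(+\infty))$.

\smallskip
The \textbf{length} of a current is $\ell^\omega_\nu(\rho)=\int f_\rho\,d\nu$, and $\ell^\varphi_\nu$ is defined by linearity in $\varphi$. This function is analytic in $\rho$. It depends continuously on $\nu$ for the weak topology, and so do its derivatives. A closed geodesic $\gamma$ is identified with its arc length measure $\nu_\gamma$. Multiples of closed geodesics are dense among currents \cite{Sigmund}, and this remains true if finitely many primitive closed geodesics are discarded.

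\subsection{Triples of flags}

Consider an ideal triangle with a positive triple of flags at its vertices. Number its sides $1,2,3$ counterclockwise and coorient them inwards. Given positive frames $p_j$ over the sides, we call $p_j$ the \textbf{entry frame} and $p_j\w$ the \textbf{exit frame} of the side $j$. A path entering through $j$ and leaving through $k$ \textbf{turns left} or \textbf{right} according to the position of the common vertex of these sides. Its matrix is $M_{jk}=p_j^{-1}p_k\w$. Note that $M_{kj}=M_{jk}^\dagger$.

An \textbf{exponential sum} on a vector space is a function $e^{l_1}+\dots+e^{l_m}$, where $m\geq0$ and the $l_i$ are real linear forms, not necessarily distinct.

\begin{proposition}[\cite{FG,GS,IO}]\label{prop:IO}
The $G$-orbits of positive triples admit global analytic coordinates $\tau\in\R^d$, and there is an analytic equivariant choice of the frames $p_j$, with the following properties.
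\begin{enumerate}
\item[(a)] $M_{jk}(\tau)=u_{jk}(\tau)e^{\theta_{jk}(\tau)}$, where $\theta_{jk}:\R^d\to\fa$ is linear and $u_{jk}$ is an entire function of $\tau$. For real $\tau$, the element $u_{jk}(\tau)$ lies in $U^+_{>0}$ for a left turn and in $U^-_{>0}$ for a right turn.
\item[(b)] For every $\omega$ and every sequence $M_1,\dots,M_m$ of matrices $M_{jk}$,
$$\Delta\big(M_1(\tau_1)e^{a_1}M_2(\tau_2)\cdots e^{a_{m-1}}M_m(\tau_m)\big)$$
is an exponential sum in the independent variables $\tau_i\in\R^d$, $a_i\in\fa$.
\end{enumerate}
\end{proposition}

\begin{proof}
We explain how to read this in \cite{IO}, where frames are called pinnings. A vertex and a reduced word for $w_0$ determine the Goncharov--Shen coordinates on the space of triples with three frames. The locus where they are positive consists of the positive triples with positive frames. The unfrozen coordinates depend only on the flags, and we let $\tau$ be their logarithms. Each side carries one frozen coordinate per simple root, and changing its frame by $e^a$ multiplies these by the numbers $e^{\pm\alpha_i(a)}$. We choose the frames whose frozen coordinates are all $1$. The $M_{jk}$ are the Wilson lines of the triangle, and they lie in $U^\pm_{>0}A$.

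Wilson lines multiply under gluing, so $g=e^{a_0}M_1e^{a_1}\cdots M_m$ is a Wilson line of a triangulated polygon. The Goncharov--Shen coordinates of that polygon are exponentials of linear forms in the $\tau_i$ and $a_i$. Theorem 1 of \cite{IO} states that, in a suitable basis of any representation, the entries of a Wilson line are Laurent polynomials in these coordinates with non-negative integer coefficients, whatever vertices and words are chosen in the triangles. Hence $\mathrm{tr}_V(g)$ is an exponential sum. For $\beta$ extremal, the coefficient of $e^{\beta(a_0)}$ in this trace is $\Delta_{\beta,\beta}(M_1e^{a_1}\cdots M_m)$, which is thus an exponential sum. This gives (b).

Taking $m=1$, with $V$ and with its dual, we see that $e^{\omega(\theta_{jk})}$ and $e^{-\omega(\theta_{jk})}$ are both exponential sums. Their product is $1$, so each has a single term and $\theta_{jk}$ is linear.
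\end{proof}

We fix such coordinates, and we number the sides of each component of $\Sigma\setminus\mu$. In the frame $p_j$ the triple is $(B^+,B^-,u_{jk}B^\mp)$. Therefore a positive triple has trivial stabilizer, and the $A$-conjugacy class of $u_{jk}(\tau)$ determines $\tau$.

\section{Shears between pairs of ideal triangles}\label{sec:shear}

\subsection{Shear cocycles}

For distinct triangles $T,T'$, the \textbf{strip} $(T,T')$ is the set of triangles separating them, ordered from $T$ to $T'$. We write $(T,T']$ when $T'$ is included. Let $k$ be a geodesic arc from $T$ to $T'$ and let $d_R$ be the length of $k\cap R$. The set $k\cap\widetilde\mu$ has measure zero, the leaves crossing $k$ are Lipschitz functions of the crossing point, and
\begin{equation}\label{eq:gaps}
\sum_{R\in(T,T')}d_R^\kappa<\infty\quad\text{for every }\kappa>0
\end{equation}
(see \cite[\S1]{Bonahon96}). Changing $k$ changes the $d_R$ by bounded factors. Since $\mu$ is complete, any three triangles have a \textbf{median}: a triangle which, for each two of the three, either separates them or is one of them.

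A \textbf{shear cocycle} is a pair $x=(\tau,\sigma)$ of $\Gamma$-invariant functions $\tau(R)\in\R^d$ and $\sigma(T,T')\in\fa$, for $T\ne T'$, such that
\begin{equation}\label{eq:cocycle}
\sigma(T',T)=\iota\sigma(T,T'),\qquad \sigma(T,T')=\sigma(T,R)+\theta_R+\sigma(R,T')
\end{equation}
for $R\in(T,T')$. Here $\theta_R=\theta_{jk}(\tau(R))$, where $j$ and $k$ are the sides of $R$ facing $T$ and $T'$. Shear cocycles form a vector space $E$. In the same way we put $M_R=M_{jk}(\tau(R))$ and
$$u_R(x)=e^{\sigma(T,R)}\,u_{jk}(\tau(R))\,e^{-\sigma(T,R)}.$$
Let $\cC$ be the set of $x\in E$ such that, for each strip, there are $C,\kappa>0$ with
\begin{equation}\label{eq:adm}
\|u_R(x)-1\|\le Cd_R^\kappa\quad\text{for all }R\in(T,T').
\end{equation}

\begin{lemma}\label{lem:cone}
The space $E$ is finite-dimensional and $\cC$ is an open convex cone. For each strip, \eqref{eq:adm} holds with uniform constants on a complex neighbourhood of any point of $\cC$.
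\end{lemma}

\begin{proof}
Lift a trivalent train-track neighbourhood of $\mu$ to $\widetilde\Sigma$. An oriented tie of a branch $b$ joins two triangles $T_b,T_b'$. Let $|x|$ be the largest of the finitely many numbers $|\tau(R)|$ and $|\sigma(T_b,T'_b)|$.

A triangle $R\in(T_b,T_b')$ meets $b$ along a spike, which has run through $r$ branches since it entered the track at a switch. Spikes narrow exponentially, so $r\le C(1+|\log d_R|)$. Follow the spike backwards. At each switch, either $T_b$ is unchanged or it is replaced by a triangle lying across one branch. By \eqref{eq:cocycle}, $\sigma(T_b,R)$ then changes by at most $C|x|$. At the last step, $\sigma(T_b,R)$ is the shear across a branch. Thus $|\sigma(T_b,R)|\le Cr|x|$.

Any arc $k$ can be cut into finitely many subarcs, each crossing the same leaves as a subarc of a tie. On each of them, $\sigma(T,R)-\sigma(T_b,R)$ is independent of $R$. Hence for every strip
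\begin{equation}\label{eq:growth}
|\sigma(T,R)|\le C|x|\,(1+|\log d_R|),\qquad R\in(T,T'].
\end{equation}
In particular $|x|=0$ implies $x=0$, so $E$ is finite-dimensional.

Put $\epsilon_R=1$ for a left turn and $\epsilon_R=-1$ for a right turn. Since the $\chi_i$ are positive on $U^\pm_{>0}$, condition \eqref{eq:adm} is equivalent to
\begin{equation}\label{eq:adm2}
\epsilon_R\,\alpha_i(\sigma(T,R))\le\kappa\log d_R+C'\quad\text{for all }i\text{ and }R.
\end{equation}
So $\cC$ is a convex cone. By the above subdivision of $k$, it suffices to test \eqref{eq:adm2} on finitely many ties. By \eqref{eq:growth}, it persists with $\kappa/2$ under a small perturbation of $x$. This gives openness, and the complex estimate follows by taking real parts.
\end{proof}

By \eqref{eq:gaps}, for $x\in\cC$ the ordered product
$$\Pi_x(T,T')=\prod_{R\in(T,T')}u_R(x)$$
converges as the limit of its finite subproducts, and it is analytic in $x$. For fixed $x$, all its subproducts lie in a compact subset of $G$.

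\subsection{Shears of a Hitchin representation}

Let $\rho$ be a Hitchin representation. Through $\xi$, each triangle $R$ acquires a vector $\tau(R)$, and entry and exit frames. Put $W(T,T')=p^{-1}p'$, where $p$ is the exit frame of the side of $T$ facing $T'$ and $p'$ is the entry frame of the side of $T'$ facing $T$. By transversality $W(T,T')\in U^-B^+$. For a finite subset $F=\{R_1<\dots<R_m\}$ of $(T,T')$, with $R_0=T$ and $R_{m+1}=T'$, put
$$\sigma_F(T,T')=\sum_{i=0}^m\delta\big(W(R_i,R_{i+1})\big)+\sum_{i=1}^m\theta_{R_i}.$$

\begin{proposition}\label{prop:shear}
As $F$ exhausts $(T,T')$, the vector $\sigma_F(T,T')$ tends to a limit $\sigma(T,T')$. The pair $x=(\tau,\sigma)$ belongs to $\cC$, and
\begin{equation}\label{eq:product}
W(T,T')=\Pi_x(T,T')\,e^{\sigma(T,T')}.
\end{equation}
\end{proposition}

\begin{proof}
Coorient the leaves crossing $k$ from $T$ to $T'$. Let $z$ be the vertex of $T'$ opposite its entry side. For a leaf $g$ crossing $k$, let $q(g)$ be the entry frame of the triple $\xi(g^+),\xi(g^-),\xi(z)$ at the side $g$, numbered $1$. It is a positive frame, and it is $\kappa$-H\"older in $g\cap k$ for some $\kappa\le1$. Multiplying by a constant element of $A$, we may assume that $q$ is the exit frame of $T$ on the exit side of $T$.

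Let $g_R$ and $g_R'$ be the entry and exit sides of $R$. By (H2), the corresponding frames of $R$ can be written $q(g_R)e^{b_R}$ and $q(g_R')e^{b_R'}$. Hence
$$q(g_R)^{-1}q(g_R')=n_Re^{a_R},\quad\text{with}\quad n_R=e^{b_R}u_{jk}(\tau(R))e^{-b_R},\quad a_R=b_R+\theta_R-b_R'.$$
By H\"older continuity, $\|n_R-1\|+|a_R|\le Cd_R^\kappa$. Put $\eta_i=q(g'_{R_i})^{-1}q(g_{R_{i+1}})$. Since $k\cap\widetilde\mu$ has measure zero and $t\mapsto t^\kappa$ is subadditive,
$$\sum_i\|\eta_i-1\|\le C\sum_{R\notin F}d_R^\kappa\longrightarrow0.$$
Now $W(R_i,R_{i+1})=e^{-b'_{R_i}}\eta_ie^{b_{R_{i+1}}}$ and $b_T'=0$. Therefore
$$\sigma_F(T,T')=b_{T'}+\sum_{R\in F}a_R+\sum_i\delta(\eta_i)\longrightarrow b_{T'}+\sum_{R\in(T,T')}a_R.$$
The relations \eqref{eq:cocycle} follow from the definition of $\sigma_F$ and from $W(T',T)=W(T,T')^\dagger$.

The same computation gives $\sigma(T,R)=b_R+\sum_{R'<R}a_{R'}$. Thus $u_R(x)$ is the conjugate of $n_R$ by the bounded element $\exp\sum_{R'<R}a_{R'}$, and \eqref{eq:adm} holds. Finally,
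$$W(T,T')=\eta_0\,n_{R_1}e^{a_{R_1}}\,\eta_1\cdots n_{R_m}e^{a_{R_m}}\,\eta_m\,e^{b_{T'}}.$$
In the limit the $\eta_i$ may be dropped. Moving the factors $e^{a_R}$ to the right then gives \eqref{eq:product}.
\end{proof}

We write $x=\Phi(\rho)$ and call $x$ the \textbf{shear coordinates} of $\rho$.

\begin{remark}
For $\PGL_n(\R)$ and the standard reduced word, the Goncharov--Shen coordinates are those of Fock and Goncharov, so $\tau$ consists of logarithms of triple ratios. Read in the exit frame of $T$, the product $\Pi_x(T,T')$ is the slithering map of \cite{BD}. By \eqref{eq:product}, $\sigma(T,T')$ gives the edge invariants of the quadrilateral obtained by sliding $T'$ against $T$. So $\Phi$ is the parameterization of \cite{BD}, up to a linear change of variables.
\end{remark}

\section{Shears determine Hitchin representations}\label{sec:coord}

\begin{theorem}\label{thm:coord}
The map $\Phi:\Hit\to\cC$ is an analytic diffeomorphism.
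\end{theorem}

\begin{proof}
\emph{Step 1: the representation associated to $x\in\cC$.} Define $W_x(T,T')$ by the right-hand side of \eqref{eq:product}. By \eqref{eq:cocycle}, it is the limit over finite subsets of the strip of
$$e^{\sigma(T,R_1)}M_{R_1}e^{\sigma(R_1,R_2)}\cdots M_{R_m}e^{\sigma(R_m,T')}.$$
Hence $W_x(T',T)=W_x(T,T')^\dagger$, and $W_x(T,T')=W_x(T,R)M_RW_x(R,T')$ for $R\in(T,T')$.

Give each triangle $R$ the triple with parameter $\tau(R)$ whose frames $p_j^0(R)$ satisfy $p^0_1(R)=1$. Put $h(T,T)=1$ and
$$h(T,T')=p^0_k(T)\,\w\,W_x(T,T')\,p_j^0(T')^{-1},$$
where $k$ and $j$ are the facing sides. The two identities above give $h(T',T)=h(T,T')^{-1}$, and $h(T,T')=h(T,R)h(R,T')$ for $R\in(T,T')$. Using the median, we obtain the latter relation for any three triangles. Since $h$ is $\Gamma$-invariant, a base triangle $T_0$ defines a representation $\rho_x(\gamma)=h(T_0,\gamma T_0)$. We move the triple and the frames of $R$ by $h(T_0,R)$. They are now $\rho_x$-equivariant, and their relative positions are given by $W_x$.

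The representation $\rho_x$ is analytic in $x$. If $x=\Phi(\rho)$, it is conjugate to $\rho$ by \eqref{eq:product}. As $\cC$ is connected, every $\rho_x$ is Hitchin. We obtain an analytic map $\Psi:\cC\to\Hit$ with $\Psi\circ\Phi=\mathrm{id}$.

\emph{Step 2: the triples are those given by the limit map $\xi$ of $\rho_x$.} Let $z$ be a vertex of $T$, and let $p$ be the entry frame of the side of $T$ whose left endpoint is $z$. We must show that $pB^+=\xi(z)$.

Take points on that side which tend to $z$. After extraction, there are distinct elements $\gamma_n$ such that the images of these points by $\gamma_n^{-1}$ converge. Then $\gamma_no\to z$. The spikes of the triangles $R_n=\gamma_n^{-1}T$ at $\gamma_n^{-1}z$ eventually cross a fixed arc, joining two triangles $T_1$ and $T_2$. Extracting again, and reversing the arc if necessary, we may assume that the arc turns left in every $R_n$. If $p'$ is the exit frame of $T_1$, then
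$$\rho_x(\gamma_n)^{-1}p=p'\,\Pi_x(T_1,R_n)\,e^{\sigma(T_1,R_n)}.$$
The middle factor stays in a compact set. The $R_n$ are distinct, so $d_{R_n}\to0$, and \eqref{eq:adm2} gives $\alpha_i(\sigma(T_1,R_n))\to-\infty$ for all $i$. So a subsequence of $\rho_x(\gamma_n)$ contracts a dense open set of flags to $pB^+$. By (H1), $pB^+=\xi(z)$.

\emph{Step 3: $\Phi(\rho_x)=x$.} By Step 2, $\rho_x$ has triangle parameters $\tau$ and matrices $W=W_x$. Since $\delta$ is invariant under conjugation by $A$,
\begin{equation}\label{eq:error}
\sigma_F(T,T')-\sigma(T,T')=\sum_{i=0}^m\delta\Big(\prod_{R_i<R<R_{i+1}}u_R(x)\Big)=O\Big(\sum_{R\notin F}d_R^\kappa\Big)
\end{equation}
for large $F$. This tends to $0$, so $\Psi$ is the inverse of $\Phi$.

\emph{Step 4: $\Psi$ is an immersion.} By (H1), $\tau(R)$ and $\sigma_F(T,T')$ are analytic functions on $\Hit$. If $d\Psi_x(y)=0$, their derivatives along $y$ vanish. The right-hand side of \eqref{eq:error} extends holomorphically and tends to $0$ uniformly near $x$, by Lemma \ref{lem:cone}. So the derivative of $\sigma(T,T')$ vanishes too, and $y=0$. A bijective analytic immersion is an analytic diffeomorphism.
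\end{proof}

From now on, lengths are regarded as functions on $\cC$.

\section{Convexity of length functions}\label{sec:convex}

We fix a weight $\omega$. Inequalities between Hessians are inequalities between quadratic forms on $E$.

\subsection{Convexity in a strip}

An \textbf{exponential series} is a finite or countable sum $Z=\sum_ne^{l_n}$, with $l_n\in E^*$, which converges on $\cC$. Since $\cC$ is open and the terms are positive and convex, the series converges locally uniformly together with all its derivatives. Differentiating twice shows that $\Hess_x\log Z(y,y)$ is the \emph{variance} of $l_n(y)$ for the probability weights $e^{l_n(x)}/Z(x)$. This has two consequences.

\smallskip
\noindent\textbf{(V1)} $\Hess\log Z(y,y)\ge0$, with equality if and only if all the $l_n(y)$ are equal.

\smallskip
\noindent\textbf{(V2)} If the terms are grouped into non-empty subseries $Z_m$, then the law of total variance gives
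$$\Hess\log Z\ge\sum_m\frac{Z_m}{Z}\Hess\log Z_m.$$

Fix a strip $(T,T')$. For an interval $I$ of it, put
$$Z(I)=\Delta\Big(\prod_{R\in I}u_R(x)\Big).$$
When $I$ is itself a strip, this function does not depend on the ambient strip, because $\Delta$ is invariant under conjugation by $A$.

Decompose the action of $u\in U^\pm$ on $V$ as $\sum_\eta u^{(\eta)}$, where $u^{(\eta)}$ adds $\eta$ to the weights. Note that $u^{(0)}$ is the identity. A \textbf{configuration} is a finitely supported family $\eta=(\eta_R)_{R\in(T,T')}$ of elements of the root lattice. Put
$$f_\eta(x)=\Delta\Big(\prod_Ru_R(x)^{(\eta_R)}\Big).$$
We have $f_0=1$, and $f_\eta=0$ unless $\sum_R\eta_R=0$.

\begin{lemma}\label{lem:series}
Each $f_\eta$ is an exponential sum on $E$, and $Z(I)$ is the sum of the $f_\eta$ over the configurations supported in $I$. In particular $Z(I)$ is an exponential series.
\end{lemma}

\begin{proof}
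For a finite set $F\subset I$ and independent variables $a_R,\tau_R$, we have
$$\Delta\Big(\prod_{R\in F}e^{a_R}u_{jk}(\tau_R)e^{-a_R}\Big)=\sum_\eta e^{\sum_R\eta_R(a_R)}\,\Delta\Big(\prod_{R\in F}u_{jk}(\tau_R)^{(\eta_R)}\Big).$$
The left-hand side is an exponential sum by Proposition \ref{prop:IO}. Distinct exponentials in the $a_R$ are linearly independent, so each term on the right is also an exponential sum. Substitute $a_R=\sigma(T,R)$ and $\tau_R=\tau(R)$, and let $F$ exhaust $I$.
\end{proof}

We next show that the contributions of disjoint substrips to the Hessian add up.

\begin{lemma}\label{lem:super}
Let $T_1<T_1'<\dots<T_m<T_m'$ be triangles of $(T,T')$. Put $I_j=(T_j,T'_j)$, $I_j^-=(T,T_j]$ and $I_j^+=[T_j',T')$. Then
$$\Hess\log Z(T,T')\ge\sum_{j=1}^m\pi_j\Hess\log Z(I_j),\qquad \pi_j=\frac{Z(I_j^-)Z(I_j)Z(I_j^+)}{Z(T,T')}.$$
\end{lemma}

\begin{proof}
Say that $j$ is \emph{free} for $\eta$ if the sums of the $\eta_R$ over $I_j^-$ and over $I_j$ both vanish. An endomorphism $B$ of weight zero satisfies $v_\omega^*\circ B=\Delta(B)v_\omega^*$, because the highest weight space is a line. So if $j$ is free, the block of factors indexed by $I_j$ in $f_\eta$ can be replaced by the scalar $f_{\eta|I_j}$.

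Group the configurations according to their set $J$ of free indices and their restriction $\eta'$ to the complement of $\bigcup_{j\in J}I_j$. Within a group, the restrictions to the $I_j$, for $j\in J$, range independently over all configurations with sum zero. Indeed, such changes do not affect which indices are free. The sum of the $f_\eta$ over the group is therefore
$$f_{\eta'}\prod_{j\in J}Z(I_j).$$
If this is not zero, then by (V1) the Hessian of its logarithm is at least $\sum_{j\in J}\Hess\log Z(I_j)$. The sum of the $f_\eta$ over all $\eta$ for which $j$ is free equals $Z(I_j^-)Z(I_j)Z(I_j^+)$. We conclude by (V2).
\end{proof}

The following lemma shows that a single weight $\omega$ detects all the coordinates. This is where we use that $G$ is simple.

\begin{lemma}\label{lem:rigid}
Suppose that $(T,T')$ turns left at $R_1$ and right at $R_2$, with $R_1<R_2$. Suppose that $\Hess_x\log Z(T,T')(y,y)=0$ for some $x\in\cC$ and $y=(\tau_y,\sigma_y)\in E$. Then $\tau_y(R)=0$ for all $R\in(R_1,R_2)$, and $\sigma_y(R,R')=0$ for all distinct $R,R'\in(R_1,R_2)$.
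\end{lemma}

\begin{proof}
The series $Z(T,T')$ contains the term $f_0=1$. By (V1), all its exponents vanish on $y$, so every $f_\eta$ is constant along the line $x+sy$.

Let $R\in(R_1,R_2)$, and let $u(s),n(s),u'(s)$ be the values of $u_{R_1},u_R,u_{R_2}$ at $x+sy$. For extremal $\beta,\beta'$, consider the configuration with values $\omega-\beta$, $\beta-\beta'$, $\beta'-\omega$ at these three triangles. It shows that
$$\Delta_{\omega,\beta}(u(s))\;\Delta_{\beta,\beta'}(n(s))\;\Delta_{\beta',\omega}(u'(s))$$
is constant. The outer factors do not vanish. Put $q_\beta(s)=\Delta_{\beta,\omega}(u'(s))/\Delta_{\beta,\omega}(u'(0))$. Comparing with the case $\beta'=\beta$, where the middle factor is $1$, we get
\begin{equation}\label{eq:minors}
\Delta_{\beta,\beta'}(n(s))=\frac{q_\beta(s)}{q_{\beta'}(s)}\,\Delta_{\beta,\beta'}(n(0)).
\end{equation}

Define $a(s)\in\fa$ by $e^{\epsilon_R\alpha_i(a(s))}=\chi_i(n(s))/\chi_i(n(0))$. Suppose that $r=\beta(\alpha_i^\vee)>0$. On $U^+$ the function $\Delta_{\beta,s_i\beta}$ is a non-zero multiple of $\chi_i^r$, and on $U^-$ the same holds for $\Delta_{s_i\beta,\beta}$. In both cases \eqref{eq:minors} gives $q_\beta/q_{s_i\beta}=e^{(\beta-s_i\beta)(a(s))}$. Since $q_\omega=1$, it follows that
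$$q_\beta(s)=e^{(\beta-\omega)(a(s))}\quad\text{for every extremal }\beta.$$
The Weyl group acts irreducibly, so the forms $\beta-\omega$ span $\fa^*$. Hence $a(s)$ does not depend on $R$. By \eqref{eq:minors}, all the $\Delta_{\beta,\beta'}$ are constant along the path $m(s)=e^{-a(s)}n(s)e^{a(s)}$.

We claim that $m(s)$ itself is constant. Let $X\subset V\otimes\mathbb{C}$ be the affine cone over the orbit of the highest weight line. By the Bruhat decomposition, a non-zero vector of $X$ is a multiple of $uv_\beta$ with $u\in U^+(\mathbb{C})$ and $\beta$ extremal, so it has a non-zero extremal coordinate. By homogeneity, the projection of $X$ to the extremal coordinates is proper. Its fibres are compact affine varieties, hence finite. The continuous path $m(s)v_{\beta'}$ lies in one fibre, so it is constant.

Thus the logarithm of the unipotent element $m(0)^{-1}m(s)$ kills every extremal vector, and so does each of its root components. But for every root $\alpha$ there is an extremal $\beta$ with $\beta(\alpha^\vee)<0$, and a non-zero vector of the root space of $\alpha$ does not kill $v_\beta$. This proves the claim.

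We have obtained $u_R(x+sy)=e^{a(s)}u_R(x)e^{-a(s)}$. Since the $A$-conjugacy class determines the triangle parameter, $\tau_y(R)=0$. Applying the $\chi_i$ then gives $s\,\sigma_y(T,R)=a(s)$, which does not depend on $R$. By \eqref{eq:cocycle}, $\sigma_y(R,R')=0$.
\end{proof}

\subsection{A lower bound for the Hessian of length}

\begin{proposition}\label{prop:lower}
Let $c$ be a geodesic crossing two triangles $T_*$ and $T_*'$ in this order. There is an open set $O\subset T^1\Sigma$, containing a vector tangent to the projection of $c$, with the following property. For each $x\in\cC$ there is $b>0$ such that, for every current $\nu$,
$$\Hess_x\ell^\omega_\nu\ \ge\ b\,\nu(O)\,\Hess_x\log Z(T_*,T_*').$$
\end{proposition}

\begin{proof}
Choose a relatively compact open neighbourhood $\widetilde O$ of $c'(0)$ and a number $L$ such that every geodesic starting in the closure of $\widetilde O$ crosses $T_*$ and then $T_*'$ during the time interval $[-L,L]$. Let $O$ be the projection of $\widetilde O$. The Hessian is continuous in $\nu$, and $\nu(O)$ is lower semicontinuous. By density, it suffices to treat a closed geodesic $\gamma$ which is not a leaf of $\mu$, with $b$ independent of $\gamma$.

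Let $T$ be a triangle crossed by the axis of $\gamma$, with exit frame $p$ and entry frame $p'$. By \eqref{eq:product},
$$e^{\omega(\sigma(T,\gamma^nT))}Z(T,\gamma^nT)=\Delta\big(p^{-1}\rho_x(\gamma)^np'\big).$$
The element $\rho_x(\gamma)$ has a simple dominant eigenvalue in $V$. Its coefficient on the right-hand side is non-zero by transversality, since the endpoints of the axis differ from those of the leaves it crosses. Hence
\begin{equation}\label{eq:limit}
\ell^\omega_\gamma=\lim_{n\to\infty}\frac1n\Big(\omega(\sigma(T,\gamma^nT))+\log Z(T,\gamma^nT)\Big).
\end{equation}
The convergence is uniform on a complex neighbourhood of $x$, so the Hessians converge. The first term in the brackets is linear in $x$.

The geodesic $\gamma$ spends time $\nu_\gamma(O)$ in $O$ during each period. Take a maximal family of such times, more than $2L$ apart, along $n$ periods. This yields at least $n\nu_\gamma(O)/4L-O(1)$ successive disjoint translates $I_j$ of $(T_*,T_*')$ inside $(T,\gamma^nT)$. For each of them $Z(I_j)=Z(T_*,T'_*)$. By Lemma \ref{lem:super}, it remains to bound $\pi_j$ below, independently of $\gamma$, $n$ and $j$.

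Translating by an element of $\Gamma$, we may assume that $I_j=(T_*,T'_*)$ and that the axis is tangent to $\widetilde O$. Let $g_0,g_1$ be the exit sides of $T,T_*$, and let $g_2,g_3$ be the entry sides of $T_*',\gamma^nT$. By \eqref{eq:product}, there are frames $q_i$ over $g_i$ such that the products of the $u_R$ over $I_j^-$, $I_j$ and $I_j^+$ are $q_0^{-1}q_1$, $q_1^{-1}q_2$ and $q_2^{-1}q_3$. For frames $q,q'$ over $g,g'$, put
$$[g|g']=\frac{|\Delta(q^{-1}q')|}{\|v_\omega^*\circ q^{-1}\|\,\|q'v_\omega\|}\le1.$$
This is a continuous function of the two points $g^-$ and $g'^+$ alone, and it is positive when they are distinct. Since $\Delta(q_i^{-1}q_i)=1$, the norms cancel in the formula
$$\pi_j=\frac{[g_0|g_1]\,[g_1|g_2]\,[g_2|g_3]}{[g_0|g_3]\,[g_1|g_1]\,[g_2|g_2]}\ \ge\ [g_0|g_1]\,[g_1|g_2]\,[g_2|g_3].$$
The leaves $g_1$ and $g_2$ are fixed. By the choice of $\widetilde O$, their endpoints stay a definite distance from the endpoints of the axis. The axis separates $g_0^-$ from $g_1^+$, and $g_2^-$ from $g_3^+$. So in both pairs the two points stay a definite distance apart, and $\pi_j$ is bounded below by compactness.
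\end{proof}

\subsection{Convexity over the Hitchin component}

Call a geodesic \textbf{recurrent} if its tangent vectors in $T^1\Sigma$ are recurrent in both time directions. By Poincar\'e recurrence, these vectors have full measure for any current and are dense in its support. Crossing a given leaf or triangle is an open condition. So whenever a geodesic of $\nu$ crosses finitely many given leaves or triangles, a recurrent geodesic of $\nu$ does too.

\begin{lemma}\label{lem:rec}
A recurrent geodesic $c$ which is not a leaf crosses every triangle it meets. It turns both left and right arbitrarily far in the past and in the future.
\end{lemma}

\begin{proof}
Since $\mu$ is complete, $c$ crosses a leaf. By recurrence it crosses translates of this leaf at times tending to $\pm\infty$, with angles bounded below. This gives the first assertion. Both endpoints of these translates converge to $c(\pm\infty)$ without reaching it.

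The left endpoint of the leaf through $c(t)$ is a monotone, locally Lipschitz function on a closed set of times of measure zero. Its variation is thus the sum of its jumps, which occur at the right turns. This endpoint is not eventually constant in either direction, so right turns occur arbitrarily far. The argument for left turns is the same.
\end{proof}

\begin{lemma}\label{lem:affine}
The function $\ell_\nu^\omega$ is affine along every segment parallel to $K(\nu)$. It is linear if all the geodesics of $\nu$ are leaves of $\mu$.
\end{lemma}

\begin{proof}
By Birkhoff's theorem, $\ell^\omega_\nu(x)$ is the integral of the forward time average $\Lambda_x(c)$ of $f_{\rho_x}$ along $c$. We only need to compare finitely many points $x$ at a time. So let $c$ be a recurrent geodesic of $\nu$ for which the corresponding averages exist. Choose $t_n\to\infty$ and $\gamma_n\in\Gamma$ with $\gamma_n^{-1}c'(t_n)\to c'(0)$. By (H3),
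$$\Lambda_x(c)=\lim_{n\to\infty}t_n^{-1}\log\|\rho_x(\gamma_n)\|_V.$$

Suppose first that $c$ is not a leaf. It crosses a triangle $T$, and then it crosses $\gamma_nT$ for large $n$. With $T$ as base triangle, $\rho_x(\gamma_n)=h(T,\gamma_nT)$ involves only parameters of triangles crossed by $c$ and shears between such triangles. Hence $\Lambda_x(c)$ is constant in the directions of $K(\nu)$.

Suppose now that $c$ is a leaf. Take a transverse arc $k$ through $c(0)$, from a triangle $T$ to a triangle $T'$, oriented so that $c$ points to the left. The leaf $c$ is the entry side of a triangle met by $k$, or a limit of such sides. So for large $n$ there is a triangle $R_n$ whose entry side crosses both $k$ and $\gamma_nk$ and stays close to $c$ in between. Let $p$ be the exit frame of $T$. Computing the entry frame of $R_n$ from $T$ and from $\gamma_nT$ gives
$$\rho_x(\gamma_n)\,p\,\Pi_x(T,\gamma_n^{-1}R_n)=p\,\Pi_x(T,R_n)\,e^{L_n(x)},$$
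where $L_n(x)=\sigma(T,R_n)-\sigma(T,\gamma_n^{-1}R_n)$ is linear in $x$. Both products $\Pi_x$ stay in a compact set. Apply this identity to $v_\omega$, and use (H3) along the entry side of $R_n$. We get $\log\|\rho_x(\gamma_n)\|_V=\omega(L_n(x))+O(1)$. Hence $\Lambda_x(c)$ is a limit of linear functions of $x$.

Both assertions follow by integration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to treat $\varphi=\omega$. Assertion (1) follows from Proposition \ref{prop:lower} and (V1).

For (2), Lemma \ref{lem:affine} shows that $K(\nu)$ lies in the kernel. Conversely, suppose that $\Hess_x\ell^\omega_\nu(y,y)=0$. Let $R\le R'$ be triangles crossed by a geodesic $c$ of $\nu$, which we may take recurrent. By Lemma \ref{lem:rec}, $c$ crosses triangles
$$T_*<R_1<R\le R'<R_2<T_*'$$
with a left turn at $R_1$ and a right turn at $R_2$. The set $O$ of Proposition \ref{prop:lower} meets the support of $\nu$, so $\nu(O)>0$. Hence $\Hess_x\log Z(T_*,T'_*)(y,y)=0$. Lemma \ref{lem:rigid} gives $\tau_y(R)=0$, and $\sigma_y(R,R')=0$ if $R\ne R'$. Thus $y\in K(\nu)$.

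For (3), assume that $\nu$ crosses every leaf, and let $y\in K(\nu)$. Every leaf is crossed by a recurrent geodesic of $\nu$. This geodesic also crosses all nearby leaves and the triangles they bound. Hence $\tau_y=0$. By compactness, any arc joining two triangles can be cut into finitely many subarcs, each having its endpoints in triangles crossed by a single geodesic of $\nu$. By \eqref{eq:cocycle}, $\sigma_y=0$.

Assume finally that $\nu$ does not cross some leaf. Then it crosses no leaf in the closure of that leaf. This closure contains a minimal lamination, which carries a non-zero transverse measure. Let $m(T,T')$ be the mass of the leaves separating $T$ from $T'$, and choose $a\ne0$ in $\fa$ with $\iota a=a$. Then $\tau=0$ and $\sigma(T,T')=m(T,T')\,a$ define a non-zero element of $K(\nu)$.
\end{proof}

\subsection{Dominance is necessary}

\begin{proposition}\label{prop:sharp}
Suppose that $\mu$ has a closed leaf $\zeta$, and let $\gamma$ be a simple closed geodesic crossing $\zeta$ exactly once. If $\ell^\varphi_\gamma$ is convex on $\cC$, then $\varphi$ is dominant.
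\end{proposition}

\begin{proof}
Orient $\zeta$ towards the left of $\gamma$. For $a\in\fa$, define $y_a\in E$ as follows. Its triangle parameters vanish. Each lift of $\zeta$ separating $T$ from $T'$ contributes $a$ to $\sigma(T,T')$ if it points to the left, and $\iota a$ otherwise. Fix $x\in\cC$. Then $x+y_a\in\cC$ for all $a$, by \eqref{eq:adm2}.

By \eqref{eq:product}, the holonomy of $\gamma$ at $x+y_a$ is conjugate to $e^ag$, where $g$ does not depend on $a$. The element $g$ is a product of totally non-negative factors, among which are elements of both $U^+_{>0}$ and $U^-_{>0}$. So $g$ and $e^ag$ are totally positive. In particular $\Delta_{\beta,\beta}(g)>0$ for extremal $\beta$, and $e^ag$ has positive eigenvalues in $V$ \cite{Lusztig,FZ}. Its spectral radius is therefore comparable to its trace.

Let $a$ be regular and let $a^+$ be its Weyl conjugate in the positive chamber. The leading term of $\mathrm{tr}_V(e^{sa}g)$ as $s\to+\infty$ is a positive multiple of $e^{s\omega(a^+)}$. By linearity in $\varphi$,
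$$s^{-1}\ell^\varphi_\gamma(x+sy_a)\longrightarrow\varphi(a^+).$$
Take $b$ with $\alpha_i(b)=0$ and $\alpha_j(b)>0$ for $j\ne i$, and put $a=b+t\alpha_i^\vee$ with $t\ne0$ small. The limit is then $\varphi(b)+|t|\varphi(\alpha_i^\vee)$. Convexity forces $\varphi(\alpha_i^\vee)\ge0$ for each $i$.
\end{proof}

\section{Applications to minima, domination and stretch lines}\label{sec:appl}

We use the standard fact that a subset of $\Hit$ on which $\lambda(\rho(\gamma))$ is bounded for each $\gamma$ is relatively compact (see \cite{Parreau}).

\subsection{Minima of length functions}

\begin{lemma}\label{lem:critical}
Let $\varphi_1,\dots,\varphi_m$ be non-zero dominant forms and let $\nu_1,\dots,\nu_m$ be currents, not all zero. A critical point of $\sum_i\ell^{\varphi_i}_{\nu_i}$ is non-degenerate and is the unique global minimum.
\end{lemma}

\begin{proof}
Say $\nu_1\ne0$. Take two distinct laminations which are both complete and minimal, such as the supports of two generic measured laminations. They have no leaf in common, so a given geodesic of $\nu_1$ fails to be a leaf of one of them, which we call $\mu$. It crosses a leaf of $\mu$ by completeness, and hence all leaves by minimality. By Theorem \ref{thm:main}, the Hessian of the sum is everywhere positive definite on the convex set $\cC$ associated to $\mu$.
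\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:min}]
Only existence remains to be shown. Let $\psi$ be the sum of the fundamental weights. Hitchin representations are positively ratioed \cite{BGLPW}. By \cite{MZ}, there is thus a current $m_\rho$ with $\ell^\psi_\gamma(\rho)=i(m_\rho,\gamma)$ for all $\gamma$, where $i$ is the intersection number of \cite{Bonahon88}. By continuity, $\ell^\psi_\nu(\rho)=i(m_\rho,\nu)$.

If $\nu$ is filling, compactness of the space of projective currents gives constants $C_\gamma$ with $i(m,\gamma)\le C_\gamma\, i(m,\nu)$ for all $m$. Since $G$ is simple, $\psi\le C\varphi$ on the positive chamber. Hence $\ell^\psi_\gamma\le CC_\gamma\,\ell^\varphi_\nu$ on $\Hit$. So $\ell^\varphi_\nu$ is proper and attains its minimum.
\end{proof}

\subsection{Strict domination}

Fix non-zero dominant forms $\varphi_1,\dots,\varphi_m$. Consider the inequalities
$$\ell_\gamma^{\varphi_i}(\rho')\le c\,\ell_\gamma^{\varphi_i}(\rho)\quad\text{for all }i\text{ and all }\gamma\in\Gamma.$$
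We say that $\rho$ \textbf{dominates} $\rho'$ if they hold with $c=1$, and \textbf{strictly dominates} $\rho'$ if they hold with some $c<1$. By density they then hold for all currents.

\begin{theorem}\label{thm:dom}
For $\rho\in\Hit$, the following are equivalent:
\begin{enumerate}
\item $\rho$ dominates no other point of $\Hit$;
\item $\rho$ strictly dominates no point of $\Hit$;
\item $\rho$ minimizes $\sum_i\ell^{\varphi_i}_{\nu_i}$ for some currents $\nu_i$, not all zero.
\end{enumerate}
Every point which does not have these properties strictly dominates one which does.
\end{theorem}

\begin{proof}
Lemma \ref{lem:critical} shows that (3) implies (1), and (1) implies (2) because lengths are positive.

Assume (2), and let $x=\Phi(\rho)$. The differentials at $x$ of the functions $\sum_i\ell^{\varphi_i}_{\nu_i}$, where the $\nu_i$ have total mass $1$, form a compact convex subset of $E^*$. Suppose that it does not contain $0$. Then there is $y\in E$ with $d\ell^{\varphi_i}_\nu(y)\le-1$ for all $i$ and all $\nu$ of mass $1$. These functions and their second derivatives are uniformly bounded near $x$. So $x$ strictly dominates $x+sy$ for small $s>0$, contrary to (2). Hence $\rho$ is a critical point of one of the sums, and Lemma \ref{lem:critical} gives (3).

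Finally, suppose that $\rho$ strictly dominates $\rho'$. As in \cite{Gupta}, consider the set $D$ of points dominated by $\rho'$. It is compact, and it is convex in $\cC$. The Liouville current crosses every leaf, so its $\varphi_1$-length is strictly convex and has a unique minimum $j$ on $D$. A point dominated by $j$ lies in $D$ and is also a minimum, so it equals $j$. Thus $j$ satisfies (1), and $\rho$ strictly dominates $j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dom}]
Let the $\varphi_i$ be the sums of the fundamental weights over the orbits of $S$. Every representation dominates its images under $S$, so a point satisfying (1) is fixed by $S$. By Theorem \ref{thm:dom}, $\rho$ strictly dominates such a point $j$, with some constant $c<1$.

Fix $\gamma$, and let $a$ be the average of $\lambda(\rho(\gamma))$ under $S$. Both $a$ and $\lambda(j(\gamma))$ are $S$-invariant points of the positive chamber. So each fundamental weight takes on $\lambda(j(\gamma))$ a value at most its value on $ca$. This means that $\lambda(j(\gamma))$ lies in the convex hull of the Weyl orbit of $ca$. Hence
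$$N\big(\lambda(j(\gamma))\big)\le c\,N(a)\le c\,N\big(\lambda(\rho(\gamma))\big).$$
\end{proof}

\subsection{Stretch lines}

Since $\cC$ is a cone, each $x\in\cC$ lies on a ray $s\mapsto sx$, $s>0$. For $\PGL_2(\R)$ these rays are Thurston's stretch lines \cite{Thurston}. Their extremal property holds for every $G$.

\begin{corollary}
Let $\varphi\ne0$ be dominant. The function $s\mapsto\ell^\varphi_\nu(sx)$ is convex, and it is strictly convex if $\nu$ crosses a non-isolated leaf of $\mu$. Moreover, for $s\ge1$,
$$\sup_{\gamma\ne1}\frac{\ell^\varphi_\gamma(sx)}{\ell^\varphi_\gamma(x)}=s.$$
\end{corollary}

\begin{proof}
A geodesic crossing a non-isolated leaf crosses infinitely many triangles in bounded time. By \eqref{eq:adm2}, the shears of $x$ between them are unbounded. So $x\notin K(\nu)$, and the first statement follows from Theorem \ref{thm:main}.

An exponential series satisfies $Z(sx)\le Z(x)^s$ for $s\ge1$. By \eqref{eq:limit} and density, $\ell^\varphi_\nu(sx)\le s\,\ell^\varphi_\nu(x)$ for every $\nu$. By Lemma \ref{lem:affine}, equality holds for the currents carried by $\mu$. Approximating a non-zero one by closed geodesics gives the supremum.
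\end{proof}

\end{document}
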